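\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\detz}{{\det}_{\zeta}}
\newcommand{\detF}{{\det}_{F}}
\newcommand{\detk}{{\det}_{\zeta}^{(k)}}
\newcommand{\Mat}{\mathrm{M}_2}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\g}{\gamma}
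\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\head}[1]{\vskip 2mm\noindent$\bullet$ \textbf{#1}\vskip 2mm}

\begin{document}

\title[Uniform bounds for zeta determinants]{Uniform Bounds for Zeta
Determinants on Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\zeta$-determinant of a twisted Dirac Laplacian on a
compact Riemannian spin three-manifold is at most $e^{Cr}$, where $r$ is the
rank of the twisting bundle and $C$ depends on neither the bundle nor its
connection. For a manifold with product boundary, $C$ is also independent of
the global boundary condition. The bound fails in every higher dimension. The
proof rests on a two-term Weyl law from below which is uniform in the
connection.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about how large the $\zeta$-determinant of a Dirac Laplacian can
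become when the gauge field and the boundary condition are allowed to vary.
Let $X$ be a compact Riemannian spin manifold with spinor bundle $S$. Let $E$
be a Hermitian bundle of rank $r$ with a unitary connection, and let $D_E$ be
the Dirac operator on $S\otimes E$. If $X$ is closed and
$\lambda_1^2\leq\lambda_2^2\leq\cdots$ are the eigenvalues of $D_E^2$, then for
$k\geq\dim\Ker D_E$ we put
\begin{equation}\label{e:detk}
 \detk D_E^2=\exp\Big(-\frac{d}{ds}_{|s=0}\ \sum_{j>k}|\lambda_j|^{-2s}\Big)\ ,
\end{equation}
the sum being continued meromorphically from large $\mathrm{Re}(s)$. The usual
determinant $\detz D_E^2$ is the case $k=\dim\Ker D_E$.

If $X$ has a boundary, near which all structures are products, then each
projection $P$ in the smooth Grassmannian $Gr_\infty(D_E)$ defines a global
boundary problem $D_P$ of Atiyah--Patodi--Singer type, with Laplacian
$\Delta_P=D_P^*D_P$. Extending his work with Wojciechowski \cite{ScWo00}, Scott
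\cite{Sc02} proved for invertible $D_P$ that
\begin{equation}\label{e:scott}
 \detz\Delta_P=\detz\Delta_{P(D)}\cdot\detF\big(S(P)^*S(P)\big)\ ,
\end{equation}
where $P(D)$ is the orthogonal Calder\'on projection and $S(P)=P\circ P(D)$.
The Fredholm determinant on the right lies in $(0,1]$, so the dependence on $P$
is under complete control. The formula says nothing about the first factor. The
gluing theorem of Loya and Park \cite{LoPa06} exchanges that factor for a
determinant on a closed manifold, which is no easier to estimate.

There are good reasons to ask for an upper bound which is independent of the
connection. In gauge theory the determinant is the weight left by the fermions
in an integral over all connections. On flat $\mathbb{R}^2$ and $\mathbb{R}^3$
the renormalized determinant is known to be largest for the zero field. This is
the diamagnetic inequality of Brydges, Fr\"ohlich and Seiler \cite{BrFrSe79}
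and Weingarten \cite{We80}; see \cite{Se82}, the survey \cite{Fr01}, and the
related conjecture in \cite{HoScSe78}. Its proof passes through reflection
positive lattice models, and a general metric has no reflections. On curved
manifolds Vafa and Witten \cite{VaWi84,At85} found that individual eigenvalues
have upper bounds independent of the connection. Those bounds do not survive
$\zeta$-regularization, which is sensitive to the exact coefficients in Weyl's
law. For Riemann surfaces, boundedness of the determinant was conjectured by
Gillet and Soul\'e on arithmetic grounds, and cases were proved in
\cite{GiSo98,Fa04,Be10}. These proofs start from an anomaly formula which has
no counterpart in dimension three.

Our main result gives the bound on every three-manifold.

\begin{thmA}
Let $X$ be a compact Riemannian spin three-manifold. There is a constant $C$,
depending only on $X$, such that the following holds for every Hermitian bundle
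$E$, of any rank $r$, and every unitary connection on $E$.
\begin{enumerate}
\item If $X$ is closed, then $\detz D_E^2\leq e^{Cr}$. Moreover, for every
$k\geq\dim\Ker D_E$,
\begin{equation}\label{e:tail}
 \log\detk D_E^2\leq C(r+k)-\tfrac23\,k\log^+(k/r)\ .
\end{equation}
\item If $X$ has a boundary, near which the metric and connection are products,
then for every $P\in Gr_\infty(D_E)$ with $D_P$ invertible,
\[
 \detz\Delta_P\leq e^{Cr}\,\detF\big(S(P)^*S(P)\big)\leq e^{Cr}\ .
\]
\end{enumerate}
\end{thmA}

No assumption is made on the curvature of $X$ or of $E$. Three is the largest
dimension in which such a statement is true, as the following table shows.

\vskip 3mm
\begin{center}
\begin{tabular}{|l|l|l|}\hline
Manifold & Supremum of $\log\detz$ in rank $r$ & Proved in\\ \hline
Closed, dimension $2$ & at most $Cr$ & Corollary \ref{c:surface}\\
Closed, dimension $3$ & at most $Cr$ & \S4\\
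With boundary, dimension $3$ & at most $Cr$, for all $P$ & \S5\\
Flat torus, dimension $\geq4$ & $+\infty$, already for $r=1$ &
 Proposition \ref{p:torus}\\ \hline
\end{tabular}
\end{center}
\vskip 3mm

Theorem A is deduced from a lower bound for the resolvent trace.

\begin{thmB}
Let $M$ be a closed Riemannian spin three-manifold. There is a constant $C$ such
that for every $E$, every unitary connection and every $0<h\leq1$,
\begin{equation}\label{e:weyl}
 \Tr\,(1+h^2D_E^2)^{-3}\ \geq\ r\left(\frac{\Vol(M)}{16\pi h^3}
 -\frac{1}{128\pi h}\int_M\Scal\ -\ Ch\right).
\end{equation}
\end{thmB}

For each fixed connection the first two terms on the right are the first two
terms of the asymptotic expansion as $h\to0$. The remainder in that expansion
cannot be bounded above uniformly. Theorem B says that it is bounded below
uniformly.

Here is the idea of the proof. Put $R=(1+h^2D_E^2)^{-1}$, and let $\g_j$ be the
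Clifford matrices. The antisymmetrized trace of $\g_iR\g_jR\g_kR$, suitably
localized, is an index, and so does not depend on the connection. H\"older's
inequality bounds it by $\Tr R^3$. The index in question is a pairing with an
Alexander--Spanier cocycle, in the manner of Connes and Moscovici
\cite{CoMo90,MoWu94}; its flat version is the winding number of the propagator
familiar from the parity anomaly \cite{CoLu89}. The principle that a nontrivial
cyclic cocycle forces a lower bound for a trace is due to Connes
\cite[\S IV.2]{Co94}, who used it asymptotically for a fixed operator.

On a curved manifold this argument reaches only the first term of
\eqref{e:weyl}. That is not enough, since the determinant requires an error
which is integrable against $dh/h$. The difficulty is that the curvature of $M$
enters through further traces, which depend on the connection and have no
uniform expansion. We write the defect in H\"older's inequality as a sum of
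squares, of size $\beta^2$, and then prove a rigidity theorem: each of these
further traces is within $O(\beta+h^2)$ of a quantity which is independent of
the connection. The curvature terms can then be absorbed by the defect. The
constants we obtain are not explicit, and we do not identify maximizing
connections.

\vskip 2mm

In \S2 we prove the index identity and the sum of squares formula. In \S3 we
prove the rigidity theorem and Theorem B. Part (1) of Theorem A is proved in
\S4, together with a diamagnetic inequality for massive determinants. Part (2)
is proved in \S5. The other dimensions are treated in \S6.


\section{An Index Identity for the Resolvent Trace}

\subsection{Analytic Preliminaries}

In \S\S2--4, $M$ is a closed Riemannian spin three-manifold. We identify vectors
with covectors and take Clifford multiplication to be self-adjoint, with
$\g(v)^2=|v|^2$. Since $M$ is parallelizable we may fix an oriented orthonormal
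frame $e_1,e_2,e_3$. The sections $\g_j=\g(e_j)$ satisfy
\[
 \g_j\g_k=\delta_{jk}+i\sum_l\epsilon_{jkl}\g_l\ ,
\]
and identify $\End S$ with $M\times\Mat$, where $\Mat$ is the algebra of complex
$2\times2$ matrices. We have $D_E=-i\sum_j\g_j\nabla_{e_j}$, so
$[f,D_E]=i\g(df)$ for a function $f$. We write $E$ for the bundle together with
its connection, and $D$ for the untwisted operator.

For $0<h\leq1$ put
\[
 R=(1+h^2D_E^2)^{-1},\qquad N=hD_ER,\qquad G_\pm=(hD_E\pm i)^{-1}=N\mp iR\ .
\]
Then $G_+G_-=R$, $N^2=R-R^2$, and $[f,G_\pm]=-ihG_\pm\g(df)G_\pm$. Hence
\begin{equation}\label{e:comm}
\begin{aligned}
 {}[f,N]&=ih\big(R\g(df)R-N\g(df)N\big)\ ,\\
 [f,R]&=-ih\big(N\g(df)R+R\g(df)N\big)\ .
\end{aligned}
\end{equation}
We shall also use
\begin{equation}\label{e:hder}
 h\dd_hR=2R^2-2R\ ,\qquad h\dd_hN=2RN-N\ .
\end{equation}
Define the normalized trace, its Schatten norms, and the quantity to be
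estimated by
\[
 \tau=\frac{h^3}{r}\Tr\ ,\qquad \|T\|_p=\tau(|T|^p)^{1/p}\ ,\qquad
 z=z(E,h)=\tau(R^3)\ .
\]

\noindent\emph{Convention}: In \S\S2--3 all functions on $M$, all sections of
$\End S$, and all constants, including those implied by $O(\cdot)$, are
independent of $E$ and $h$. Dependence on $E$ is indicated by writing
$O_E(\cdot)$.

\vskip 2mm

We need two standard facts about a \emph{fixed} $E$. First, the curvature of $E$
contributes a traceless term to the Lichnerowicz formula, so that
\cite{BeGeVe92}
\begin{equation}\label{e:heat}
 \Tr e^{-tD_E^2}=\frac{2r}{(4\pi t)^{3/2}}
 \Big(\Vol(M)-\frac t{12}\int_M\Scal+O_E(t^2)\Big)
\end{equation}
as $t\to0$. Since $(1+x)^{-3}=\frac12\int_0^\infty u^2e^{-u(1+x)}du$, this gives
\begin{equation}\label{e:fixed}
 z(E,h)=\frac{\Vol(M)}{16\pi}-\frac{h^2}{128\pi}\int_M\Scal+O_E(h^4)\ .
\end{equation}
Second, $N$ and $R$ are semiclassical pseudodifferential operators of orders
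$-1$ and $-2$, and $R$ has the scalar principal symbol $(1+|\xi|^2)^{-1}$. If
$A$ is such an operator of order less than $-3$, then $\tau(A)$ is bounded and
tends to $(2\pi)^{-3}r^{-1}\int_{T^*M}\tr\sigma(A)$ as $h\to0$; see \cite{Zw12}.

\head{Words and their traces}

A \emph{word} is a finite product of letters $N$, $R$ and smooth sections of
$\End S$. Let $\Ww$ be the linear span of the functions $(E,h)\mapsto\tau(w)$,
where $w$ is a word with at least three letters $R$. Since $N$ and $R$ are
contractions, H\"older's inequality gives $W=O(z)$ for each $W\in\Ww$.

Let $T_1,\dots,T_p$ be words which together contain at least three letters $R$.
For sections $a_1,\dots,a_p$ of $\End S$ set
\[
 \langle a_1\otimes\cdots\otimes a_p\,;\,T_1,\dots,T_p\rangle
 =\tau(a_1T_1\cdots a_pT_p)\ .
\]
This is $O(z\prod\|a_b\|_\infty)$. A smooth function $k:M^p\to\Mat^{\otimes p}$
has a rapidly convergent expansion in products of eigenfunctions of the scalar
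Laplacian. The definition therefore extends by continuity to
$\langle k;T_1,\dots,T_p\rangle$, and this too is $O(z)$. We call $k$ the
\emph{coefficient}, and we extend the notation linearly in each $T_b$.
Coefficients with values in $(T^*M)^{\boxtimes p}$ are converted to
$\Mat^{\otimes p}$ by $\g$. We say that $k$ vanishes to order $j$ if its
derivatives of order less than $j$ vanish on the diagonal
$\{x_1=\dots=x_p\}$.

Fix an embedding $y=(y^\alpha)$ of $M$ in a Euclidean space, and vector fields
$V_\alpha$ on $M$ such that
\begin{equation}\label{e:V}
 \sum_\alpha dy^\alpha(v)\,V_\alpha=v\qquad(v\in TM)\ .
\end{equation}

\begin{lem}\label{l:kernel}
If $k$ vanishes to order $j\geq0$, then
$\langle k;T_1,\dots,T_p\rangle=O(h^jz)$. Moreover, there is a $W\in\Ww$ with
\[
 \langle k;T_1,\dots,T_p\rangle=h^jW+O(h^4z)\ .
\]
\end{lem}

\begin{proof}
The functions $y^\alpha(x_b)-y^\alpha(x_{b+1})$, $1\leq b<p$, generate the ideal
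$\Ii$ of the diagonal in $C^\infty(M^p)$. By Taylor's theorem $k$ is a finite
sum of terms, each of which is a product of $j$ generators with a smooth
coefficient $k'$. Multiplying a coefficient by a generator amounts to replacing
$T_b$ by $[y^\alpha,T_b]$. By \eqref{e:comm} this commutator is $h$ times a
linear combination of words, each having at least as many letters $R$ as $T_b$.
This proves the first statement.

For the second, note that $k'(x_1,\dots,x_p)$ equals $k'(x_1,\dots,x_1)$ modulo
$\Ii$. Iterating, $k'$ is a finite sum of elementary tensors modulo $\Ii^4$. The
elementary tensors give $W$, and the first statement applies to the remainder.
\end{proof}

\subsection{The Index Identity}

For functions $f_0,\dots,f_3$ put $c_b=\g(df_b)$ and
\[
 I(f_0\otimes f_1\otimes f_2\otimes f_3)=\tau(f_0G_+c_1Rc_2Rc_3G_-)\ .
\]
This extends continuously to $\phi\in C^\infty(M^4)$. Write $d_b$ for the
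differential in the variable $x_b$. Since
$G_-f_0G_+=f_0R+ihG_-c_0R$, we have
\begin{equation}\label{e:Isplit}
 I(\phi)=\big\langle (d_1d_2d_3\phi)_{|x_0=x_3};R,R,R\big\rangle
 +ih\big\langle d_0d_1d_2d_3\phi;R,R,R,G_-\big\rangle\ .
\end{equation}

\begin{lem}\label{l:variation}
If $\phi$ is antisymmetric in its four variables, then
\[
 \dd_hI(\phi)=8i\,\big\langle d_0d_1d_2d_3\phi;R,R,R,RN\big\rangle\ .
\]
\end{lem}

\begin{proof}
Both sides are continuous in $\phi$, locally uniformly in $h$. So we may assume
that $\phi=\sum_\pi\sgn(\pi)f_{\pi0}\otimes\cdots\otimes f_{\pi3}$. Let $U$ be
the unitary operator $(hD_E+i)(hD_E-i)^{-1}=1+2iG_-$. Then
\[
 U^{-1}f_bU-f_b=2hG_+c_bG_-\ ,\qquad Z:=U^{-1}\dd_hU=-2ih^{-1}N\ .
\]
Take anticommuting symbols $\vartheta_0,\dots,\vartheta_3$ which commute with
all operators, and put
\[
 f=\sum_b\vartheta_bf_b\ ,\qquad f'=U^{-1}fU\ ,\qquad\theta=f'-f\ .
\]
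The trace is now cyclic in the graded sense, and
$\Tr(f\theta^3)=8r\,I(\phi)\,\vartheta_0\vartheta_1\vartheta_2\vartheta_3$. As
the $f_b$ commute, $f^2=f'^2=0$. Hence
\[
 f\theta+\theta f=-\theta^2\ ,\qquad f'\theta+\theta f'=\theta^2\ ,
\]
and $\theta^2$ commutes with both $f$ and $f'$. It follows that
$\dd_h\Tr(f\theta^3)=\Tr(\dot\theta\,\Xi)$, where
$\dot\theta=\dd_h\theta=f'Z-Zf'$ and
\[
 \Xi=-\theta^2f+\theta f\theta-f\theta^2=-3f\theta^2-\theta^3
 =-3f'\theta^2+2\theta^3\ .
\]
The operator $\Xi$ has order at most $-4$, so it is trace class. Since
$\Xi f'+f'\Xi=2\theta^4$, we obtain
\[
 \dd_h\Tr(f\theta^3)=-\Tr\big(Z(\Xi f'+f'\Xi)\big)=-2\Tr(Z\theta^4)\ .
\]
Substituting the formulas for $Z$ and $\theta$ gives the lemma.
\end{proof}

Given points $x=(x_0,\dots,x_q)$ close together and a point $s$ of the standard
$q$-simplex, let $\sigma_x(s)$ be their Riemannian barycentre \cite{Ka77}. This
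is the nearby solution $\sigma$ of $\sum_bs_b\exp_\sigma^{-1}x_b=0$. It is
smooth in $(x,s)$, and is compatible with permutations and with restriction to
faces. For $K\in C^\infty(M)$ define, near the diagonal of $M^4$,
\[
 \phi_K(x_0,\dots,x_3)=\int_{\sigma_x}K\,d\mathrm{vol}\ ,
\]
the integral of a $3$-form over a singular simplex. Extend $\phi_K$ to $M^4$ by
a symmetric cut-off. It is antisymmetric. By Stokes' theorem
$\sum_{b=0}^4(-1)^b\phi_K(x_0,\dots,\widehat{x_b},\dots,x_4)=0$ near the
diagonal of $M^5$. Applying $d_0d_1d_2d_3$ kills every term but the last, so
\begin{equation}\label{e:closed}
 d_0d_1d_2d_3\phi_K=0\quad\text{near the diagonal.}
\end{equation}
Define
\[
 \kappa_K=-i\,(d_1d_2d_3\phi_K)_{|x_0=x_3}\ ,\qquad
 J_K=\langle\kappa_K;R,R,R\rangle\ .
\]

In oriented normal coordinates about any point,
$\exp_\sigma^{-1}x=x-\sigma$ up to terms of third order. So
$\sigma_x(s)=\sum s_bx_b+O(|x|^3)$. The volume form is $(1+O(|x|^2))\,dx$.
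Therefore
\begin{equation}\label{e:taylor}
\begin{aligned}
 \phi_K&=\tfrac16K(0)\det(x_1-x_0,x_2-x_0,x_3-x_0)+O(|x|^4)\ ,\\
 \phi_1&=\tfrac16\det(x_1-x_0,x_2-x_0,x_3-x_0)+O(|x|^5)\ .
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{e:kappa}
 \kappa_K=K\,t_2\ \text{ on the diagonal},\qquad
 t_2:=\frac1{6i}\sum_{j,k,l}\epsilon_{jkl}\,\g_j\otimes\g_k\otimes\g_l\ .
\end{equation}

\begin{prop}\label{p:index}
For each $K\in C^\infty(M)$,
\[
 h\dd_hJ_K=O(h^7z)\ ,\qquad J_K=\frac1{16\pi}\int_MK+O(h^7z)\ .
\]
\end{prop}

\begin{proof}
Differentiate \eqref{e:Isplit}, using \eqref{e:hder} and Lemma
\ref{l:variation}. This expresses $h\dd_hJ_K$ through terms with coefficient
$d_0d_1d_2d_3\phi_K$. By \eqref{e:closed} and Lemma \ref{l:kernel} these are
$O(h^7z)$.

Fix $E$ and let $h\to0$. By \eqref{e:kappa}, Lemma \ref{l:kernel} and the
semiclassical trace formula,
\[
 J_K\longrightarrow\frac{2}{(2\pi)^3}\int_MK\int_{\mathbb{R}^3}
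 \frac{d\xi}{(1+|\xi|^2)^3}=\frac1{16\pi}\int_MK\ .
\]
For $h'\leq h$ we have
$(1+h'^2\lambda^2)^{-1}\leq(h/h')^2(1+h^2\lambda^2)^{-1}$, and hence
$z(E,h')\leq(h/h')^3z(E,h)$. Integrating the first estimate over $0<h'\leq h$
now gives the second.
\end{proof}

\subsection{A Sum of Squares}

We measure the failure of $R$ to commute with Clifford multiplication by the
operators
\begin{equation}\label{e:B}
 B_j=[R,\g_j]+\sum_\alpha[y^\alpha,R]\,\g(\nabla_{V_\alpha}e_j)\ .
\end{equation}
The second term compensates for the rotation of the frame. Define
$\beta,\beta_*\geq0$ by
\[
 \beta^2=\sum_j\|B_jR^{1/2}\|_2^2\ ,\qquad
 \beta_*^2=\Big\|\sum_j\g_jB_jR^{1/2}\Big\|_2^2\ .
\]
By the Cauchy--Schwarz inequality $\beta_*^2\leq3\beta^2$, so that
\begin{equation}\label{e:defect}
 \tfrac13\beta^2\ \leq\ \tfrac16(5\beta^2-\beta_*^2)\ \leq\ \tfrac56\beta^2\ .
\end{equation}

\begin{prop}\label{p:squares}
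There is a $W\in\Ww$ such that
\[
 z=\frac{\Vol(M)}{16\pi}+\frac16(5\beta^2-\beta_*^2)+h^2W+O(h^4z)\ .
\]
\end{prop}

\begin{proof}
Each of $z$, $J_1$, $\beta^2=\sum\tau(B_jRB_j^*)$ and $\beta_*^2$ has the form
$\langle k;R,R,R\rangle$. Such an expression depends only on the average of $k$
over cyclic permutations. Write $k\sim k'$ if the cyclic average of $k-k'$
vanishes to order $2$.

Let $t\in\Mat^{\otimes3}$ be invariant under rotations of the $\g_j$. Near the
diagonal define a coefficient $k_t(x_1,x_2,x_3)$ by expressing the $b$-th factor
of $t$ in the frame at $x_b$ obtained from the frame at $x_1$ by parallel
transport along the short geodesic. The holonomy around the triangle
$x_1x_2x_3$ is the identity up to second order. Since $t$ is invariant, using
$x_2$ or $x_3$ as the base point changes $k_t$ only by a term which vanishes to
order $2$. Hence $k_t\sim k_{t'}$ whenever $t'$ is a cyclic permutation of $t$.
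We abbreviate $k_t$ to $t$, and put $t_0=1\otimes1\otimes1$ and
$t_1=\sum_j\g_j\otimes\g_j\otimes1$.

The coefficient of $z$ is $t_0$. The coordinate coframe of normal coordinates
agrees with the radially parallel coframe up to second order. So by
\eqref{e:taylor} the coefficient of $J_1$ is $\sim t_2$.

The Schwartz kernel of $B_j$ is
$R(x,x')\g(\tilde e_j(x,x'))-\g_j(x)R(x,x')$, where
\[
 \tilde e_j(x,x')=e_j(x')+\sum_\alpha\big(y^\alpha(x)-y^\alpha(x')\big)
 (\nabla_{V_\alpha}e_j)(x')\ .
\]
By \eqref{e:V}, this is the parallel transport of $e_j(x)$ to $x'$, up to second
order. Take $x_1$ to be the outer variable in $\tau(B_jRB_j^*)$. Then the
coefficient of $\beta^2$ is
\[
 \sim\ 3t_0+\sum_j\big(1\otimes\g_j\otimes\g_j-\g_j\otimes\g_j\otimes1
 -\g_j\otimes1\otimes\g_j\big)\ \sim\ 3t_0-t_1\ .
\]
In the same way the coefficient of $\beta_*^2$ is
\[
 \sim\ 9t_0+\sum_{j,k}\g_k\g_j\otimes\g_j\otimes\g_k
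 -3\sum_j\big(\g_j\otimes\g_j\otimes1+\g_j\otimes1\otimes\g_j\big)
 \ \sim\ 9t_0-5t_1+6t_2\ .
\]
Thus the coefficient of $z-J_1-\frac16(5\beta^2-\beta_*^2)$ is $\sim0$. The
result follows from Lemma \ref{l:kernel} and Proposition \ref{p:index}.
\end{proof}

\begin{lem}\label{l:untwisted}
For the trivial line bundle with the trivial connection, $\beta=O(h^2)$.
\end{lem}

\begin{proof}
For a section $a$ of $\End S$, the Lichnerowicz formula shows that $[D^2,a]$
equals $-2\sum_k(\nabla_{e_k}a)\nabla_{e_k}$ plus an operator of order zero.
Also $[R,a]=-h^2R[D^2,a]R$. Modulo $h^2$ times semiclassical operators of order
$-2$ we therefore have
\[
 B_j=2h\sum_kR\,\g(\nabla_{e_k}e_j)\,h\nabla_{e_k}R
 -2h\sum_{k,\alpha}R\,dy^\alpha(e_k)\,h\nabla_{e_k}R\,
 \g(\nabla_{V_\alpha}e_j)\ .
\]
Since $R$ has scalar principal symbol, the principal symbols of the two sums
cancel by \eqref{e:V}. So $h^{-2}B_j$ is a semiclassical operator of order $-2$,
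and $\tau(B_jRB_j^*)=O(h^4)$.
\end{proof}


\section{Rigidity of Traces and the Uniform Weyl Law}

Let $z_0(h)$ be the value of $z$ for the trivial line bundle. It is bounded on
$(0,1]$ by \eqref{e:fixed}. Let $\Ss$ be the class of pairs $(E,h)$ with
$z(E,h)\leq\sup z_0$. In this section all estimates are asserted on $\Ss$, so
that every $W\in\Ww$ is $O(1)$.

\begin{thm}\label{t:rigid}
For each $W\in\Ww$ there are constants $a,b$ such that
\[
 W=a+bh+O(\beta+h^2)\ .
\]
\end{thm}

For functions $F,F'$ on $\Ss$ write $F\equiv F'$ if
\[
 F-F'=hW'+O(\beta+h^2)\qquad\text{for some }W'\in\Ww\ .
\]
It suffices to show that every $W\in\Ww$ is $\equiv$ a constant. Indeed, we then
have $W=a+hW'+O(\beta+h^2)$, and a second application gives
$W'=b+O(\beta+h)$.

\subsection{Moving and Differentiating Letters}

\begin{lem}\label{l:move}
Let $w$ be a word with at least three letters $R$. Let $w'$ be obtained from $w$
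by moving a scalar function, or one letter $R$, to another position. Then
$\tau(w)\equiv\tau(w')$.
\end{lem}

\begin{proof}
For a scalar function this is immediate from \eqref{e:comm}.

The letter $R$ commutes with $N$ and $R$. By cyclicity it is therefore enough to
prove that
\begin{equation}\label{e:move}
 \tau\big([R,a]\,L\,v\big)\equiv0\ ,
\end{equation}
where $a$ is a section of $\End S$, $L$ is $N$ or $R$, and the word $Lv$
contains at least two letters $R$. (To move $R$ across only a part of a product
of consecutive sections, compare both positions with the position at the end of
that product.)

Write $a=a_0+\sum a_j\g_j$ with scalar functions $a_j$. By \eqref{e:B} and
\eqref{e:comm}, $[R,a]-\sum a_jB_j$ is $h$ times a linear combination of words,
each containing a letter $R$. This part contributes an element of $h\Ww$ to
\eqref{e:move}.

It remains to bound $\tau(a_jB_jLv)$. If $L=R$, then $v$ contains a letter $R$,
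and this trace is at most a constant times
\[
 \|B_jR^{1/2}\|_2\,\|R^{1/2}\|_6\,\|R\|_3\leq\beta z^{1/2}\ .
\]
If $L=N$, then $N$ is $R^{1/2}$ times a contraction and $v$ contains two letters
$R$. The trace is then at most a constant times
$\|B_jR^{1/2}\|_2\|R\|_4^2\leq\beta z^{1/2}$.
\end{proof}

Let $\Aa$ be the algebra freely generated over $\mathbb{C}$ by $\Mat$ and two
symbols $N,R$, with the unit of $\Mat$ as unit. Its elements act as linear
combinations of words. Define derivations $\dd_1,\dd_2,\dd_3$ of $\Aa$,
vanishing on $\Mat$, by
\begin{equation}\label{e:der}
 \dd_jN=R\g_jR-N\g_jN\ ,\qquad \dd_jR=-N\g_jR-R\g_jN\ .
\end{equation}

\begin{lem}\label{l:parts}
If $w\in\Aa$ is a monomial with at least three letters $R$, and
$K\in C^\infty(M)$, then $\tau(K\,\dd_jw)\equiv0$.
\end{lem}

\begin{proof}
Put $v^\alpha_j=\langle V_\alpha,e_j\rangle$. Since functions commute,
\[
 0=(ih)^{-1}\sum_\alpha\tau\big(Kv_j^\alpha\,[y^\alpha,w]\big)\ .
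\]
Expand the commutator by \eqref{e:comm}, and write
$\g(dy^\alpha)=\sum_kdy^\alpha(e_k)\g_k$. Move the functions $dy^\alpha(e_k)$ to
the front by Lemma \ref{l:move}. By \eqref{e:V} we have
$\sum_\alpha v^\alpha_j\,dy^\alpha(e_k)=\delta_{jk}$, so what remains is
$\tau(K\dd_jw)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:rigid}}

Fix $K\in C^\infty(M)$. For $u\in\Aa$ let $\omega(u)$ be the class of
$\tau(KR^3u)$ modulo $\equiv$. This is linear in $u$. By Lemma \ref{l:move},
every element of $\Ww$ is $\equiv$ a finite sum of functions $\tau(KR^3u)$, with
various $K$ and $u$. So we must show that each $\omega(u)$ is the class of a
constant.

\head{Reduction to a commutative algebra}

Lemma \ref{l:move} and the cyclicity of $\tau$ give, for $u,v\in\Aa$,
\begin{equation}\label{e:tracial}
 \omega(uv)=\omega(vu)\ ,\qquad\omega(uRv)=\omega(Ruv)\ .
\end{equation}
Put $n_j=\frac12(N\g_j+\g_jN)$. Apply Lemma \ref{l:parts} to $w=R^2uRv$, and
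move three letters $R$ to the front in each term. Wherever $\dd_j$ has fallen on
one of the three displayed letters $R$, it leaves a factor $-2n_j$ in that
place. Thus
\[
 \omega(\dd_j(uv))=4\,\omega(n_juv)+2\,\omega(un_jv)\ .
\]
Taking $u=1$, and comparing the result with the general case, we obtain
\begin{equation}\label{e:ward}
 \omega(\dd_ju)=6\,\omega(n_ju)\ ,\qquad\omega(un_jv)=\omega(n_juv)\ .
\end{equation}
It follows that $\omega$ vanishes on the two-sided ideal generated by
$[R,\Aa]$, the $[n_j,\Aa]$, and $N^2-R+R^2$; the last of these acts as the zero
operator. Let $\overline\Aa$ be the quotient of $\Aa$ by this ideal.

In any algebra containing $\Mat$ unitally we can write, uniquely,
$N=\nu_0+\sum\nu_j\g_j$ with the $\nu$'s commuting with $\Mat$. Then
$n_j=\nu_j+\nu_0\g_j$. In $\overline\Aa$ the $n_j$ are central, and this forces
$\nu_0=0$. Hence in $\overline\Aa$
\[
 N=\sum_jn_j\g_j\ ,\qquad\sum_jn_j^2=R-R^2\ ,
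\]
and $\overline\Aa$ is generated by $\Mat$ and the central elements
$R,n_1,n_2,n_3$. Each $\g_j$ is a commutator in $\Mat$. So by \eqref{e:tracial},
$\omega$ is determined by its values on the monomials $n^\mu R^k$, where
$\mu=(\mu_1,\mu_2,\mu_3)$ is a multi-index.

\head{A recursion}

In $\overline\Aa$ we have $N\g_jN=2n_jN-\g_j(R-R^2)$. By \eqref{e:der}, the
images of $\dd_jR$ and $\dd_jn_l$ in $\overline\Aa$ are therefore $-2n_jR$ and
$\delta_{jl}R-2n_jn_l$. Taking $u=n^\mu R^k$ in the first identity of
\eqref{e:ward} gives
\begin{equation}\label{e:rec}
 (6+2|\mu|+2k)\,\omega(n_jn^\mu R^k)=\mu_j\,\omega(n^{\mu-1_j}R^{k+1})\ ,
\end{equation}
where $1_j$ is the $j$-th unit multi-index, and the right side is zero if
$\mu_j=0$. By induction on $|\mu|$, each $\omega(n^\mu R^k)$ is a multiple of
some $\omega(R^l)$. Next take $\mu=1_j$ in \eqref{e:rec} and sum over $j$. This
gives
\[
 \omega(R^{k+2})=\frac{2k+5}{2k+8}\,\omega(R^{k+1})\qquad(k\geq0)\ .
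\]
Hence every $\omega(u)$ is a linear combination of $\omega(1)$ and $\omega(R)$.

\head{Normalization}

By \eqref{e:kappa} and Lemmas \ref{l:kernel} and \ref{l:move}, the class of
$J_K$ is $\omega(1)$. Now differentiate $J_K=\langle\kappa_K;R,R,R\rangle$ in
$h$, using \eqref{e:hder} and remembering the factor $h^3$ in $\tau$. Applying
the same two lemmas to the result shows that the class of $h\dd_hJ_K$ is
$6\omega(R)-3\omega(1)$. By Proposition \ref{p:index}, $\omega(1)$ and
$\omega(R)$ are therefore the classes of the constants $\frac1{16\pi}\int K$ and
$\frac1{32\pi}\int K$. This completes the proof. \qed

\begin{rem}
The relation $\sum n_j^2=R-R^2$ defines a three-sphere. It is the one-point
compactification of momentum space, through $R=(1+|\xi|^2)^{-1}$ and
$n_j=\xi_jR$. The two solutions of \eqref{e:rec} are the measure
$R^3\,d\xi$ and the point mass at infinity. The index identity fixes the total
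mass, and its derivative in $h$ excludes the point mass.
\end{rem}

\subsection{Proof of Theorem B}

By Proposition \ref{p:squares} and Theorem \ref{t:rigid}, on taking real parts,
there is a real polynomial $q$ such that on $\Ss$
\begin{equation}\label{e:main}
 z=q(h)+\tfrac16(5\beta^2-\beta_*^2)+O(h^2\beta+h^4)\ .
\end{equation}
Since $Ch^2\beta\leq\frac13\beta^2+\frac34C^2h^4$, the first inequality of
\eqref{e:defect} gives $z\geq q(h)-O(h^4)$ on $\Ss$.

The trivial line bundle lies in $\Ss$ for all $h$. For it, \eqref{e:main},
\eqref{e:defect} and Lemma \ref{l:untwisted} give $z_0(h)=q(h)+O(h^4)$. Hence
\begin{equation}\label{e:compare}
 z(E,h)\geq z_0(h)-Ch^4
\end{equation}
on $\Ss$. Outside $\Ss$ we have $z(E,h)>z_0(h)$, so \eqref{e:compare} holds for
all $E$ and all $0<h\leq1$. Inserting the expansion \eqref{e:fixed} of $z_0$
gives \eqref{e:weyl}. \qed


\section{An Application to Closed Three-Manifolds}

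We pass from the resolvent trace to the determinant by a Mellin transform. The
case $n=2$ of the next lemma is needed in \S6.

\begin{lem}\label{l:mellin}
Let the underlying closed manifold have dimension $n=2$ or $3$. Put
$\nu=(n+3)/2$ and $F(h)=\Tr(1+h^2D_E^2)^{-\nu}$. Suppose that there is a
function $p(h)=p_0h^{-n}+p_1h^{2-n}$ such that, for all $E$,
\[
 F(h)=rp(h)+O_E(h)\ ,\qquad F(h)\geq rp(h)-Crh\qquad(0<h\leq1)\ .
\]
Then there are constants $C'$ and $c>0$, independent of $E$, such that for all
$k\geq\dim\Ker D_E$ and $0<\e\leq1$
\begin{equation}\label{e:mellin}
 \log\detk D_E^2\leq C'r\e^{-n}+k(2\log\e+c)\ .
\end{equation}
\end{lem}

\begin{proof}
Put $F_k(h)=\sum_{j>k}(1+h^2\lambda_j^2)^{-\nu}$. For
$n/2<\mathrm{Re}(s)<\nu$,
\[
 \sum_{j>k}|\lambda_j|^{-2s}=g(s)\int_0^\infty h^{2s-1}F_k(h)\,dh\ ,\qquad
 g(s)=\frac{2\Gamma(\nu)}{\Gamma(s)\Gamma(\nu-s)}\ .
\]
Here $g(s)=2s(1+cs+O(s^2))$, with
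$c=\Gamma'(\nu)/\Gamma(\nu)-\Gamma'(1)>0$. As $h\to0$ we have
$F_k(h)=rp(h)-k+O_{E,k}(h)$. The continuation to $s=0$ is therefore $g(s)$ times
\begin{multline*}
 \int_0^\e h^{2s-1}(F_k+k-rp)\,dh+\int_\e^\infty h^{2s-1}F_k\,dh\\
 +\frac{rp_0\,\e^{2s-n}}{2s-n}+\frac{rp_1\,\e^{2s+2-n}}{2s+2-n}
 -\frac{k\e^{2s}}{2s}\ .
\end{multline*}
Differentiating at $s=0$ gives
\begin{multline*}
 \log\detk D_E^2=-2\int_0^\e(F_k+k-rp)\,\frac{dh}h
 -2\int_\e^\infty F_k\,\frac{dh}h\\+O(r\e^{-n})+k(2\log\e+c)\ ,
\end{multline*}
where the implied constant depends only on $p_0,p_1$ and $n$. Since
$F_k\geq0$ and $F_k+k\geq F\geq rp-Crh$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem A(1)]
By \eqref{e:fixed} and Theorem B the lemma applies with $n=3$. Taking
$\e=e^{-c/2}$ gives $\log\detk D_E^2\leq Cr$ for every $k\geq\dim\Ker D_E$.
Taking $\e=1$ when $k\leq r$, and $\e=(r/k)^{1/3}$ when $k>r$, gives
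\eqref{e:tail}.
\end{proof}

\begin{rem}
(1) For the trivial bundle of rank $r$, Weyl's law shows that the two sides of
\eqref{e:tail} differ by $O(r+k)$. The constant $\frac23$ is therefore sharp.

(2) A Clifford module over $M$ splits, under the action of the volume element,
into two twisted spinor bundles. So Theorem A(1) covers every compatible Dirac
operator on a closed oriented three-manifold.

(3) By pushing bundles forward, the same constant works on all finite Riemannian
covers of $M$, with $r$ replaced by the rank times the degree of the cover.
\end{rem}

For massive determinants we obtain the diamagnetic inequality on $M$, with an
error which tends to zero as the mass grows.

\begin{thm}
There is a constant $C$ such that for all $E$ and all $m\geq1$
\[
 \log\detz(D_E^2+m^2)\leq r\log\detz(D^2+m^2)+\frac{Cr}{m}\ .
\]
\end{thm}

\begin{proof}
By \eqref{e:heat}, $\Theta(t):=\Tr e^{-tD_E^2}-r\Tr e^{-tD^2}$ is
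$O_E(t^{1/2})$ as $t\to0$. Hence the difference of the logarithms equals
\[
 -\int_0^\infty e^{-tm^2}\Theta(t)\frac{dt}t
 =-\int_0^\infty u^2\Big(\Tr(D_E^2+m^2+u)^{-3}-r\Tr(D^2+m^2+u)^{-3}\Big)du\ ,
\]
by Fubini's theorem. Apply \eqref{e:compare} with $h=(m^2+u)^{-1/2}$. It shows
that the last bracket is at least $-Cr(m^2+u)^{-7/2}$, and the result follows on
integrating.
\end{proof}


\section{An Application to Global Boundary Problems}

Let $X$ be a compact Riemannian spin three-manifold with boundary $Y$. Assume
that the metric and the connection are products in some collar of $Y$. There
\[
 D_E=\sigma(\dd_u+D_Y)\ ,\qquad\sigma=-i\g(\dd_u)\ ,
\]
where $u$ is the inward normal coordinate and $D_Y$ is a twisted Dirac operator
on $Y$ which anticommutes with $\sigma$.

Let $H$ be the $L^2$-closure of the space of boundary values of solutions of
$D_E\psi=0$, and let $P(D)$ be the orthogonal projection onto $H$. One has
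$\sigma H=H^\perp$, and $H$ is the graph of a unitary map from the
$i$-eigenspace of $\sigma$ to the $(-i)$-eigenspace \cite{BoWo93}. The smooth
Grassmannian $Gr_\infty(D_E)$ consists of the orthogonal projections $P$ such
that $P-P(D)$ is smoothing. The operator $D_P$ is $D_E$ on the domain
$\{\psi\in H^1:P(\psi_{|Y})=0\}$, and $S(P)=P\circ P(D):H\to\ran(P)$. The
$\zeta$-function of $\Delta_P=D_P^*D_P$ is regular at zero by the work of Grubb
\cite{Gr99}.

We use two known results. The first is Scott's formula \eqref{e:scott}, which is
\cite[Theorem A]{Sc02}. The second is the following case of the gluing formula
of Loya and Park \cite{LoPa06}. It was also obtained by Y.~Lee; see the account
in \cite{HuLe13}.

\begin{thm}[\cite{LoPa06}]\label{t:LP}
Let $\mathcal D$ be an invertible compatible Dirac operator on a closed manifold
$X_1\cup_YX_2$, of product form $\sigma(\dd_u+D_Y)$ near $Y$. Let the Cauchy
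data space of $X_j$ be the graph of the unitary map $K_j$. Let $\Delta_j$ be the
Laplacian on $X_j$ defined by the orthogonal projection onto that space. Then
\[
 \frac{\detz\mathcal D^2}{\detz\Delta_1\,\detz\Delta_2}
 =2^{-\zeta(D_Y^2,0)-\dim\Ker D_Y}\,
 \Big|\detF\tfrac12\big(I-K_1^{-1}K_2\big)\Big|^2\ .
\]
\end{thm}

\begin{proof}[Proof of Theorem A(2)]
Let $M=X\cup_Y(-X)$ be the double of $X$. Take the operator $D_E$ on the first
copy and $-D_E$ on the second, and glue the bundles by $\sigma$. This gives the
invertible double $\mathcal D$ of \cite[Ch.~9]{BoWo93}. It is a compatible Dirac
operator on a bundle of rank $2r$. Both the orientation and Clifford
multiplication change sign on the second copy, so the volume element acts by the
same scalar on both. Hence $\mathcal D=D_{E'}$ for a Hermitian bundle $E'$ of
rank $r$ with unitary connection, relative to a fixed spin structure on $M$. The
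Riemannian manifold $M$ does not depend on $E$.

The two Cauchy data spaces are $H$ and $\sigma H$, so $K_2=-K_1$, and the
Fredholm determinant in Theorem \ref{t:LP} equals $1$. Both $\Delta_1$ and
$\Delta_2$ are unitarily equivalent to $\Delta_{P(D)}$. The number
$\zeta(D_Y^2,0)+\dim\Ker D_Y$ is the constant term in the expansion of
$\Tr e^{-tD_Y^2}$. As in \eqref{e:heat}, the curvature of $E$ does not
contribute to it, and it equals
\[
 -\frac{2r}{48\pi}\int_Y\Scal_Y=-\frac{r\chi(Y)}6\ .
\]
Combining Theorem \ref{t:LP} with \eqref{e:scott} therefore gives
\[
 \detz\Delta_P=2^{-r\chi(Y)/12}\,\big(\detz D_{E'}^2\big)^{1/2}\,
 \detF\big(S(P)^*S(P)\big)\ .
\]
Theorem A(1) on $M$ bounds the product of the first two factors by $e^{Cr}$. The
operator $S(P)^*S(P)$ is a positive contraction on $H$, so the last factor is at
most $1$.
\end{proof}


\section{Other Dimensions}

\head{Dimension two}

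The three-dimensional estimate descends to surfaces. For Dolbeault Laplacians it
gives the bound of Gillet and Soul\'e in the stronger form suggested in
\cite[\S1.2.4]{GiSo98}, where the constant is linear in the rank and does not
depend on the holomorphic structure.

\begin{cor}\label{c:surface}
Let $\Sigma$ be a closed Riemannian spin surface. There is a constant $C$ such
that $\detz D_E^2\leq e^{Cr}$ for all $E$. The same bound holds for
$\detz(\bar\dd^*\bar\dd)$ on the sections of any Hermitian holomorphic bundle of
rank $r$.
\end{cor}

\begin{proof}
Pull $E$ back to $\Sigma\times\mathbb{R}/2\pi\mathbb{Z}$, with the periodic spin
structure on the circle. The Dirac Laplacian there has the eigenvalues
$\lambda_j^2+l^2$, $l\in\mathbb{Z}$. By Poisson summation,
\[
 \sum_l(a^2+h^2l^2)^{-3}=\frac{3\pi}{8h}\,a^{-5}\big(1+O(h^4)\big)
\]
uniformly for $a\geq1$ and $0<h\leq1$. Take $a^2=1+h^2\lambda_j^2$ and sum over
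$j$. Then \eqref{e:fixed} and Theorem B give the hypotheses of Lemma
\ref{l:mellin} for $n=2$, and \eqref{e:mellin} gives the first claim.

For a Hermitian holomorphic bundle $V$, take $E=V\otimes K_\Sigma^{-1/2}$. Then
$D_E$ is unitarily equivalent to $\sqrt2(\bar\dd+\bar\dd^*)$, and the nonzero
spectrum of $D_E^2$ consists of two copies of that of $2\bar\dd^*\bar\dd$. With
$k=\dim\Ker D_E$ we have $\zeta(D_E^2,0)=rp_1-k$. Hence
\[
 2\log\detz(\bar\dd^*\bar\dd)=\log\detz D_E^2+(k-rp_1)\log2\ .
\]
Now choose $\e$ in \eqref{e:mellin} with $2\log\e+c+\log2\leq0$.
\end{proof}

\head{Dimension four and above}

\begin{prop}\label{p:torus}
Let $n\geq4$, and give $T^n=\mathbb{R}^n/\mathbb{Z}^n$ a spin structure which is
antiperiodic in the last direction. There is a sequence of line bundles $E$ with
unitary connection such that $D_E$ is invertible and $\detz D_E^2\to\infty$.
\end{prop}

\begin{proof}
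Let $m=1$ or $2$, with $q=n-2m\geq1$, and write $T^n=(T^2)^m\times T^q$. On each
factor $T^2$ take a line bundle of degree $d\geq1$ with constant curvature
$b=2\pi d$, and let $E$ be their tensor product. On such a factor the Dirac
Laplacian has the eigenvalue $0$ with multiplicity $d$, and the eigenvalues
$2lb$, $l\geq1$, with multiplicity $2d$. Hence
\[
 \Tr e^{-tD_E^2}=d^m\coth^m(bt)\,\Theta_q(t)\ ,\qquad
 \coth^mx=1+2m\sum_{l\geq1}l^{m-1}e^{-2lx}\ .
\]
Here $\Theta_q$ is the untwisted heat trace on $T^q$. It decays exponentially as
$t\to\infty$, so $D_E$ is invertible. As $t\to0$ it equals
$c\,t^{-q/2}+O(t^\infty)$, with $c>0$.

The term $1$ in the expansion of $\coth^m$ contributes $O(d^m)$ to
$\zeta'(D_E^2,0)$. In the remaining sum, replacing $\Theta_q(t)$ by
$c\,t^{-q/2}$ also costs $O(d^m)$, because
$0\leq\coth^m(bt)-1\leq\coth^m(2\pi t)-1$. After this replacement the sum
contributes to $\zeta(D_E^2,s)$ the function
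\[
 c_m\,d^{n/2}(4\pi d)^{-s}\Big(s+1-\frac n2\Big)^{m-1}\Phi(s)\ ,\qquad
 \Phi(s)=\frac{\Gamma(s+1-\frac n2)\,\zeta_R(s+1-\frac n2)}{\Gamma(s)}\ ,
\]
where $c_m>0$ and $\zeta_R$ is the Riemann zeta function. If $4$ divides $n$
then $\Phi(0)\neq0$. Otherwise $\Phi$ has a simple zero at $0$. Since $m<n/2$,
we find as $d\to\infty$ that
\[
 \log\detz D_E^2\sim c_m\Big(1-\frac n2\Big)^{m-1}d^{n/2}\times
 \begin{cases}\Phi(0)\log d&\text{if }4\mid n\ ,\\
 -\Phi'(0)&\text{otherwise.}\end{cases}
\]
For $n=4$ we have $\Phi(0)=1/12$, so the determinant tends to infinity with
$m=1$. For $n\geq5$ both values of $m$ are available and they give opposite
signs, so one of them has the required property.
\end{proof}


\end{document}
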